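\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[cor]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ul}{\underline}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Long element Kloosterman sums on $\GL(n)$]{Asymptotically optimal bounds for long element Kloosterman sums on $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the best power saving over the trivial bound for Kloosterman sums attached to the long Weyl element of $\GL(n)$ and two non-degenerate characters is $\frac{3}{2n}+O(n^{-3/2})$. The upper bound is uniform in the prime and the moduli, and explicit in the characters. It rests on a factorization of the sum into sums of smaller rank with large moduli and a coefficient controlled by a Hall--Littlewood polynomial.
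\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical and generalized Kloosterman sums}
The size of the classical Kloosterman sum is governed by the theorem of Weil and Sali\'e \cite{We,Sa}. With the standard character $e$ of $\Q_p/\Z_p$, it reads
\begin{equation}\label{weil}
\int_{\Z_p^\times}e(\alpha x+\beta/x)\,dx\ll\max(1,|\alpha|_p,|\beta|_p)^{-1/2}\qquad(\alpha,\beta\in\Q_p).
\end{equation}
The exponent $1/2$ is best possible. We ask what takes its place in higher rank.

Let $G=\GL(n)$ over $\Q_p$ with $n\ge2$, let $K=G(\Z_p)$, and let $U$ be the group of upper triangular unipotent matrices, with $U(\Z_p)$ of volume $1$. We consider characters
\[
\psi(u)=e\Big(\sum_{j<n}\psi_ju_{j,j+1}\Big),\qquad \psi'(u)=e\Big(\sum_{j<n}\psi'_ju_{j,j+1}\Big),\qquad \psi_j,\psi'_j\in\Z_p\setminus\{0\}.
\]
For $r\in\Z_{\ge0}^{n-1}$ put $|r|=r_1+\dots+r_{n-1}$ and $C^*=\diag(p^{-r_1},p^{r_1-r_2},\dots,p^{r_{n-1}})$. Let $w_l$ be an antidiagonal matrix with entries $\pm1$. The long element Kloosterman sum is
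\[
\Kl_p(\psi,\psi',C^*w_l)=\int_U\int_U 1_K(uC^*w_lu')\,\psi(u)\psi'(u')\,du\,du'.
\]
This is a finite sum of roots of unity. By D\k{a}browski and Reeder \cite{DR} it has $O_{n,\varepsilon}(p^{(1+\varepsilon)|r|})$ terms, which gives the trivial bound. An estimate by $p^{(1-\delta+\varepsilon)|r|}$ is said to have saving $\delta$.

For $n=3$, non-trivial bounds go back to \cite{BFG,St,DF}. For general $n$, Blomer and Man \cite{BM} obtained a saving $\delta\gg n^{-2}$ and asked whether $\delta$ can be taken independent of $n$. A power saving was found independently by Miao \cite{Mi}. Linn \cite{Li} treated all Weyl elements and reached $\delta=1/(2n(n-1))$ for the long one. For fixed $p$, a power saving for the long element is now known on all split groups \cite{CCLY}.

\subsection{The best saving for the long Weyl element}
We measure the characters by
\[
\mc Q=\prod_{j<n}|\psi_j\psi'_j|_p^{-j(n-j)/2}.
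\]

\begin{theorem}\label{thm1}
There is an absolute constant $C_0$ such that
\[
\Kl_p(\psi,\psi',C^*w_l)\ll_{n,\varepsilon}\mc Q^{\delta}\,p^{(1-\delta+\varepsilon)|r|},\qquad \delta=\frac{3}{2(n+C_0\sqrt n)},
\]
for all $n$, $p$, $r$, $\psi$, $\psi'$ as above and all $\varepsilon>0$.
\end{theorem}

The constant $3/2$ cannot be increased, whatever the valuations of the characters.

\begin{theorem}\label{thm2}
Let $p$ be sufficiently large in terms of $n$, and let $m\ge1$ and $\nu_1,\dots,\nu_{n-1}\ge0$ be integers. There are characters with $v_p(\psi_j)=v_p(\psi'_j)=\nu_j$ and a modulus with $p^{|r|}=\mc Q\,p^{m(n^3-n)/3}$ such that
\[
|\Kl_p(\psi,\psi',C^*w_l)|\ge\mc Q^{\delta}\,p^{(1-\delta)|r|},\qquad\delta=\frac{3}{2(n+1)}.
\]
\end{theorem}

\begin{cor}
Let $\delta_n$ be the supremum of the savings that hold uniformly in $p$, $r$ and characters with $p\nmid\psi_j\psi'_j$. Then
\[
\delta_n=\frac{3}{2n}+O(n^{-3/2}).
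\]
\end{cor}

\textbf{Remarks:} The implied constant in Theorem \ref{thm1} does not depend on $p$. By twisted multiplicativity the same saving therefore holds for global Kloosterman sums to arbitrary moduli.

The bounds of \cite{BM,Li} are uniform in $\psi'$. No saving beyond $1/(n-1)$ can have this property: for trivial $\psi'$, $p\nmid\psi_j$ and $r=(1,\dots,1)$, the Casselman--Shalika formula gives the value $-(p-1)^{n-2}$. So it is essential to use both characters.

We do not determine $\delta_n$ exactly for an individual $n$. We have not optimized $C_0$, and Theorem \ref{thm1} is of interest for large $n$.

\subsection{The method}
We attach a Newton polygon to the modulus and the characters. In Section \ref{sec3} we factor the Kloosterman sum along the edges of this polygon. This is a version of the germ expansion of Jacquet and Ye \cite{JY} that is valid for all moduli. It uses the compact groups behind the theory of Howe vectors \cite{Ro,Ba}.

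The factors are estimated in Section \ref{sec4}. We use the coordinates of Givental \cite{Gi}, in which the phase has the same shape as in \cite[Theorem 1]{BM}; see \cite{CGZ} for related formulae over finite fields. The main point is that only strata with interlacing Newton polygons need to be retained.

The coefficient in the factorization is controlled by the degree in $t$ of a Hall--Littlewood polynomial. In Section \ref{sec5} we bound this degree by means of vanishing theorems on flag varieties and a sorting game. The lower bound uses the description of the critical points by Toeplitz matrices, which is due to Rietsch \cite{Ri} and builds on work of Peterson.

\section{Newton polygons}\label{sec2}

Let $B$ be the group of \emph{lower} triangular matrices and $T$ the diagonal torus. Put $N=\binom n2$ and $\rho=(\frac{n+1}2-i)_{1\le i\le n}$. In a scalar product, $\rho$ is taken to have the appropriate length. We write $x_+=\max(x,0)$. Implied constants may depend on $n$, except in Subsections \ref{soft} and \ref{refined} and in Section \ref{sec5}, where they are absolute.

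Let $\Delta_k(g)$ be the lower left $k\times k$ minor of $g$, with $\Delta_0=1$. If all these minors are non-zero, then $g$ lies in the big cell, so $g=uau'$ with $u,u'\in U$ and $a$ antidiagonal. We then put
\[
x(g)=\Big(\frac{\Delta_k(g)}{\Delta_{k-1}(g)}\Big)_{1\le k\le n},\qquad v(g)=v_p(x(g)),\qquad W(g)=\sum_{i<n}(u_{i,i+1}+u'_{i,i+1}).
\]

For $v\in\mathbb R^n$ let $V_k=v_1+\dots+v_k$. For $s\ge0$ let $\mu(v,s)=(\mu_1\le\dots\le\mu_n)$ be the slopes of the lower convex hull of the points
\[
(k,\,V_k-sk(n-k)),\qquad 0\le k\le n.
\]
A \emph{block of $v$ at time $s$} is a maximal interval $(a,b]$ of indices on which $\mu(v,s)$ is constant. Vertices persist as $s$ grows, so blocks can only split. For large $s$ they are singletons.

Let $V_k(s)$ be the height of the hull at $k$ plus $sk(n-k)$. Then $V_k(s)\le V_k$, with equality at vertices. For a block $(a,b]$, $a\le k\le b$ and $a<j\le b$ we have
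\begin{equation}\label{hull}
\begin{split}
V_k(s)&=\frac{(b-k)V_a+(k-a)V_b}{b-a}+s(k-a)(b-k),\\
\mu_j(v,s)&=\frac{V_b-V_a}{b-a}+s(a+b-n).
\end{split}
\end{equation}
We call $v$ \emph{deep} if $\mu(v,0)=0$, that is, if $V_n=0$ and all $V_k\ge0$. In this case $\ip v\rho=\sum_kV_k$.

Now let $s\ge0$ be rational. Put $\|X\|_s=\max_{i,j}|X_{ij}|_p\,p^{s(i-j)}$, and let $K_s$ be the group of $g$ with $\|g^{\pm1}\|_s\le1$. Then $K_0=K$, and $B\cap K_s$ shrinks as $s$ grows. Choose $\varpi$ of valuation $s$ in a finite extension of $\Q_p$. Conjugation by $D=\diag(\varpi^{-1},\dots,\varpi^{-n})$ turns $\|\cdot\|_s$ into the maximum norm. Let $\inv_s(g)$ be the increasing sequence of valuations of the elementary divisors of $DgD^{-1}$. The level sets of $\inv_s$ are compact and bi-invariant under $K_s$.

The lattice
\[
\mf j=\{X\text{ strictly upper triangular}:\|X\|_s\le1\}+\{X:\|X\|_s<p^{-s}\}
\]
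is closed under multiplication and topologically nilpotent. Hence $J_s=1+\mf j$ is an open subgroup of $K_s$. Gaussian elimination gives $J_s=(U\cap K_s)(B\cap J_s)$. The formula
\[
\theta(g)=e\Big(p^{-1}\sum_{i<n}g_{i,i+1}\Big)
\]
defines a character both of $U$ and of $J_s$.

\begin{lemma}\label{support}
Let $F$ be a function on $G$ with $F(jgj')=\bar\theta(j)\bar\theta(j')F(g)$ for $j,j'\in J_s$. If $g$ lies in the big cell and $F(g)\ne0$, then $\inv_s(g)=\mu(v(g),s)$.
\end{lemma}

\begin{proof}
Let $f$ be the matrix with ones on the subdiagonal and zeros elsewhere. Let $\mf j^*$ be the dual of $\mf j$ under the pairing $e(\tr(XY)/p)$. An element of $\mf j^*$ has norm at most $p^s=\|f\|_s$, and its strictly lower triangular part has norm less than $1$.

Since $F(g)\neq0$, we have $\theta(1+Z)=\theta(1+gZg^{-1})$ for $Z\in\mf j\cap g^{-1}\mf jg$. Thus $f-g^{-1}fg\in\mf j^*+g^{-1}\mf j^*g$, and so $gX=Yg$ for some $X,Y\in f+\mf j^*$.

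Conjugate $g,X,Y$ by $D$, and multiply $X,Y$ by $\varpi$. Then $X,Y$ are integral, and their reductions $\bar X,\bar Y$ are of the form $f$ plus an upper triangular matrix. Under such a matrix a non-zero vector in $\langle e_1,\dots,e_{n-k}\rangle$ generates a space of dimension greater than $k$. So every stable subspace of dimension $k$ meets $\langle e_1,\dots,e_{n-k}\rangle$ trivially.

Write $g=k_1\diag(t_1,\dots,t_n)k_2$, where $k_1^{\pm1},k_2^{\pm1}$ are integral and $|t_1|_p\ge\dots\ge|t_n|_p$. Suppose that $|t_k|_p>|t_{k+1}|_p$. We have
\[
(k_1^{-1}Yk_1)_{ij}=t_it_j^{-1}(k_2Xk_2^{-1})_{ij}.
\]
Hence $\bar k_1\langle e_1,\dots,e_k\rangle$ is stable under $\bar Y$, and $\bar k_2^{-1}\langle e_{k+1},\dots,e_n\rangle$ is stable under $\bar X$. It follows that the lower left $k\times k$ minor of $k_1$ and the upper left $k\times k$ minor of $k_2$ are units. By the Cauchy--Binet formula, $|\Delta_k(g)|_p=|t_1\cdots t_k|_p$.

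This equality also holds for $k=n$, and the inequality $\le$ holds for every $k$. So the polygon with slopes $v_p(t_i)$ is the lower convex hull of the points $(k,v_p(\Delta_k(g)))$. Finally, the conjugation by $D$ has lowered $v_p(\Delta_k)$ by $sk(n-k)$.
\end{proof}

\section{A factorization}\label{sec3}

We recall some facts on the Steinberg representation $\St$ of $G(\F_p)$, see \cite{Ca}. It has dimension $p^N$ and occurs once in $\ell^2(G(\F_p)/B(\F_p))$. The $\bar\theta$-eigenspace of $U(\F_p)$ in the latter space lies in $\St$ and is spanned by the unit vector $\xi=p^{-N/2}\sum_u\theta(u)1_{uB}$.

The $B(\F_p)$-invariants of $\St$ are spanned by a unit vector $\eta$, on which the finite Hecke algebra acts by the sign character. In particular $|\ip{w\eta}\eta|=p^{-\ell(w)}$ for a permutation matrix $w$. The projection of $1_B$ to $\St$ has squared norm $p^N/[G(\F_p):B(\F_p)]\asymp1$, so $|\ip\xi\eta|\asymp p^{-N/2}$.

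Let $L$ be a block diagonal Levi subgroup with upper and lower unipotent radicals $R$ and $R^-$. Let $e_R,e_{R^-}$ be the projections onto their invariants. Both $\St^R$ and $\St^{R^-}$ are the Steinberg representation of $L(\F_p)$. Comparing $\ip\xi\eta=\ip{e_{R^-}\xi}\eta$ with the corresponding scalar product for $L$, we obtain
\begin{equation}\label{proj}
\|e_{R^-}\xi\|\asymp p^{-\frac12\dim R}.
\end{equation}

Let $\mc B_n(g)=\ip{g\xi}\xi$ for $g\in K$, and $\mc B_n(g)=0$ otherwise. For antidiagonal $a$ define
\[
\mc O(F,a)=p^{-\ip{v(a)}\rho}\int_U\int_UF(uau')\theta(uu')\,du\,du',\qquad\Psi_n(x(a))=\mc O(\mc B_n,a).
\]

Let $y\in\Z^n$ be weakly increasing, with decreasing rearrangement $\mu$. The Hall--Littlewood polynomial \cite[Chapter III]{Ma2} is
\begin{equation}\label{HL}
P_y(z;t)=\sum_{w\in\mf S_n}w\bigg(z^\mu\,\frac{\prod_{\mu_i>\mu_j}(1-tz_j/z_i)}{\prod_{i<j}(1-z_j/z_i)}\bigg).
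\end{equation}
Let $\Pi_y(t)$ be the Poincar\'e polynomial of the stabilizer of $y$ in $\mf S_n$, and put
\[
N(y)=\#\{(i,j):y_i<y_j\},\qquad k(y)=N(y)-\deg_tP_y\ge0.
\]

Given $\psi,\psi',r$, choose diagonal matrices $A,A'$ such that $A_j/A_{j+1}=p\psi_j$, $A'_j/A'_{j+1}=p\psi'_j$ and $A_n,A'_n$ are units. Put
\[
a=AC^*w_lA'^{-1},\qquad v=v(a),\qquad y=\mu(v,0).
\]
Then $v_k=v_p(A_{n+1-k}C^*_{n+1-k}/A'_k)$, whence
\begin{equation}\label{height}
\ip{v+2\rho}\rho=|r|-\log_p\mc Q.
\end{equation}
Let $d_1,d_2,\dots$ be the lengths of the blocks of $v$ at time $0$. If $y\in\Z^n$, we can write
\[
a=w\,p^y\,\diag(a_1,a_2,\dots),\qquad p^y=\diag(p^{y_1},\dots,p^{y_n}).
\]
Here $w$ is the permutation matrix that reverses the order of the blocks and preserves the order within each block. The matrix $a_j$ is antidiagonal of size $d_j$, and $v(a_j)$ is deep.

\begin{prop}\label{factor}
The Kloosterman sum vanishes unless $y\in\Z^n$. In that case
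\[
\Kl_p(\psi,\psi',C^*w_l)=c\,p^{|r|}\prod_j\Psi_{d_j}(x(a_j)),\qquad c\ll(1+\|y\|)^Np^{-k(y)}.
\]
If $y=0$ and $A^{-1}A'\in K$, then $c=1$.
\end{prop}

\begin{proof}
Let $\omega_A$ be the volume of $AU(\Z_p)A^{-1}$. Since $\psi(u)=\theta(AuA^{-1})$, and similarly for $\psi'$, a change of variables gives
\[
p^{-|r|}\Kl_p(\psi,\psi',C^*w_l)=(\omega_A\omega_{A'})^{-1/2}\mc O(1_{AKA'^{-1}},a).
\]
The unit vector $1_{AK}\in\ell^2(G/K)$ is fixed by $B(\Z_p)$. Its stabilizer in $U(\Z_p)$ is $AU(\Z_p)A^{-1}$, on which $\theta$ is trivial. So its projection to the $\bar\theta$-eigenspace of $U(\Z_p)$ equals $\omega_A^{1/2}\xi_A$, where $\xi_A$ is a unit $\bar\theta$-eigenvector of $J_0$. Therefore
\[
p^{-|r|}\Kl_p(\psi,\psi',C^*w_l)=\mc O(F,a),\qquad F(g)=\ip{g\xi_{A'}}{\xi_A}.
\]

By Lemma \ref{support}, only $g=uau'$ with $\inv_0(g)=y$ contribute. This forces $y\in\Z^n$. Let $L,R,R^-$ correspond to the blocks of $y$, and write $g=u_1wp^yhu_2$. Here $h\in L$, $u_2\in R$, and $u_1$ lies in the upper unipotent radical belonging to $wLw^{-1}$.

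We claim that $\inv_0(g)=y$ if and only if $u_1,u_2,h\in K$. Sufficiency is clear. Conversely, each non-trivial entry of $u_1$ or $u_2$ is, up to sign, a $k\times k$ minor of $g$ divided by $\Delta_k(g)$, where $k$ is a vertex of the polygon. So these entries are integral, and $\inv_0(p^yh)=y$. Each diagonal block of $h$ has unit determinant. Considering the blocks in turn, we find $h\in K$. Hence
\begin{equation}\label{levi}
\mc O(F,a)=p^{-\ip y\rho}\,\mc O_L\big(h\mapsto F(wp^yh)1_K(h),\ \diag(a_1,a_2,\dots)\big),
\end{equation}
where $\mc O_L$ is the analogue of $\mc O$ for $L$.

By the spherical Plancherel theorem \cite{Ma1}, $\ell^2(G/K)$ is a direct integral of unramified principal series $\pi_z$ with $|z_i|=1$. The invariants in $\pi_z$ of the principal congruence subgroup of level $p$ form the representation $\ell^2(G(\F_p)/B(\F_p))$. So the components of $\xi_A$ and $\xi_{A'}$ are multiples of $\xi$. By Cauchy--Schwarz, $F$ is an integral of the functions $F_z(g)=\ip{\pi_z(g)\xi}\xi$ against a measure of total variation at most $1$.

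Let $E$ be the compression of $\pi_z(p^y)$ to $\St$. It commutes with $L(\F_p)$. Moreover $E=e_REe_{R^-}$, because $p^{-y}R(\Z_p)p^y$ and $p^yR^-(\Z_p)p^{-y}$ are trivial modulo $p$. By Schur's lemma, $E$ is $\|E\|$ times an isometry $\St^{R^-}\to\St^R$. For $h\in L(\Z_p)$ we have
\[
F_z(wp^yh)=\ip{hEe_{R^-}\xi}{e_Rw^{-1}\xi}.
\]
Both $Ee_{R^-}\xi$ and $e_Rw^{-1}\xi$ are $\bar\theta$-eigenvectors of $U\cap L$ in $\St^R$. Thus $F_z(wp^yh)=F_z(wp^y)\prod_j\mc B_{d_j}(h_j)$, and \eqref{levi} gives the factorization with
\[
c=p^{-\ip y\rho}F(wp^y).
\]
The last assertion of the proposition follows as well.

It remains to bound $c$. Applying \eqref{proj} to $L$ and to $wLw^{-1}$ gives $F_z(wp^y)\ll p^{-N(y)}\|E\|$. The vector $E\eta$ is fixed by $(B\cap L)R=w^{-1}Bw$, so it is a multiple of $w^{-1}\eta$. Hence $p^{-N(y)}\|E\|=|\ip{\pi_z(p^y)\eta}\eta|$. Replacing $z$ by $z^{-1}$ if necessary, we have
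\[
\ip{\pi_z(p^y)\eta}\eta=p^{\ip y\rho}\,\frac{\Pi_y(t)}{\Pi_0(t)}P_y(z;t)\Big|_{t=p}.
\]
Indeed, with the spherical vector in place of $\eta$ and $t=1/p$ this is Macdonald's formula. That formula holds as an identity in the affine Hecke algebra with quadratic relations $(T_i-q^{1/2})(T_i+q^{-1/2})=0$ and indeterminate $q$, see \cite{NR}. The substitution $q^{1/2}\mapsto-q^{-1/2}$ preserves the relations and interchanges the trivial and the sign idempotent.

Finally, $\Pi_y(p)/\Pi_0(p)\le p^{-N(y)}$. By \eqref{HL}, the coefficient of each power of $t$ in $P_y$ is a signed sum of at most $2^N$ Weyl characters of dimension $O((1+\|y\|)^N)$. This gives the bound for $c$.
\end{proof}

\section{Non-trivial bounds for deep moduli}\label{sec4}

Put $\gamma(1)=0$, $\gamma(2)=1$ and $\gamma(d)=\binom{d-1}2$ for $d\ge3$.

\begin{prop}\label{deep}
Let $v=v_p(x)$ be deep. Then $\Psi_n(x)\ll(1+\|v\|)^Np^{-S/2}$ for some $S\ge\gamma(n)$ satisfying
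\begin{equation}\label{Sineq}
(1+C_1n^{-1/2})S\ge\gamma(n)+\frac3n\ip v\rho,
\end{equation}
where $C_1$ is an absolute constant.
\end{prop}

This is trivial for $n=1$, so let $n\ge2$.

\subsection{General preparation}
For generic $b\in B$ let $b^l=u^la^lu'^l$ be the upper left $l\times l$ block of $b$, and put $x^l=x(b^l)$. The three-term Pl\"ucker and Jacobi identities for minors give, for $i<l$,
\begin{equation}\label{edges}
u^l_{l-i,l-i+1}-u^{l-1}_{l-i,l-i+1}=\frac{x^{l-1}_i}{x^l_i},\qquad u'^{\,l}_{i,i+1}-u'^{\,l-1}_{i,i+1}=\frac{x^l_{i+1}}{x^{l-1}_i},
\end{equation}
where entries that do not exist are read as $0$. Therefore
\[
W(b)=\sum_{l=2}^nW_l,\qquad W_l=\sum_{i<l}\Big(\frac{x^{l-1}_i}{x^l_i}+\frac{x^l_{i+1}}{x^{l-1}_i}\Big).
\]
The change of variables $b\mapsto(\Delta_k(b^l))_{k\le l}$ is triangular and birational, with $\partial\Delta_k(b^l)/\partial b_{lk}=\pm\Delta_{k-1}(b^{l-1})$. So additive Haar measure on the entries of $b$ is
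\[
db=\prod_{k\le n}|\Delta_k(b)|_p\,d^*b,\qquad d^*b=\prod_{l\le n}d^*x^l,\qquad d^*x^l=\prod_{i\le l}\frac{dx^l_i}{|x^l_i|_p}.
\]

On the big cell, additive Haar measure is $\prod_{k<n}|\Delta_k|_p^2\,dx\,du\,du'$. Moreover, $\mc B_n$ is $p^N$ times the two-sided average, against $\theta$ over $U(\Z_p)$, of the indicator function of the lower triangular Iwahori subgroup. Comparing the measures, we obtain
\begin{equation}\label{asB}
\int\Psi_n(x)\phi(x)\,d^*x=\int_{B(\Z_p)}\phi(x(b))\,e(W(b)/p)\,d^*b
\end{equation}
for $\phi\in C_c^\infty((\Q_p^\times)^n)$.

A \emph{pattern} is a family $\ul v=(v^l)_{l\le n}$ of rows $v^l\in\Z^l$ with $v^n=v$. For $x^n=x$ put
\[
\Psi(\ul v,x)=\int_{v_p(x^l)=v^l}e\Big(p^{-1}\sum_{l=2}^nW_l\Big)\prod_{l<n}d^*x^l.
\]
We regard each monomial in \eqref{edges} as an \emph{edge} joining its two variables. Its \emph{level} is $1$ minus its valuation. The edges of $W_l$ form a path. Let $M_l\ge0$ be the largest sum of levels of a matching in this path, and put
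\[
M=M_2+\dots+M_{n-1}.
\]
Let $\ell_i$ be the largest level of an edge at $x_i^{n-1}$. Let $M'$ be the sum of $(\ell_i)_+$ over those $i$ for which no edge from $x_i^{n-1}$ to row $n-2$ has level $\ell_i$. Finally put $S(\ul v)=\max(M,M')$.

\begin{lemma}\label{single}
We have $\Psi(\ul v,x)\ll p^{-S(\ul v)/2}$ and
\begin{equation}\label{top}
\sum_{i<n}(v_i-v_{i+1})_+\le6S(\ul v).
\end{equation}
There are $O((1+X+\|v\|)^N)$ patterns all of whose levels are at most $X$, and these include all patterns with $S(\ul v)\le X$.
\end{lemma}

\begin{proof}
By Plancherel's theorem, the operator on $L^2(\Z_p^\times)$ with kernel $e(p^{-\ell}x/x')$ has norm at most $p^{-\ell/2}$. Consider the operator with kernel $e(W_l/p)$ from functions of $x^{l-1}$ to functions of $x^l$, with the valuations prescribed by $\ul v$. Choose a matching, and fix the variables that it does not cover.

Every unmatched edge now involves at most one free variable, or it links the output variable of one matched edge with the input variable of a neighbouring one. In the second case we apply the operator of the former edge first, then multiply by the linking phase, and then apply the operator of the latter edge. On a path these requirements are compatible. So we obtain a composition of one-variable operators and unimodular multipliers.

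By Cauchy--Schwarz in the fixed variables, the operator with kernel $e(W_l/p)$ has norm at most $p^{-M_l/2}$. Composing these operators for $l<n$ gives $|\Psi(\ul v,x)|\le p^{-M/2}$.

Alternatively, fix all variables except the $x_i^{n-1}$ that are counted in $M'$. The integral over these factors into integrals of the form \eqref{weil} with $\max(|\alpha|_p,|\beta|_p)=p^{\ell_i}$. This gives $\Psi(\ul v,x)\ll p^{-M'/2}$.

A path is a union of two matchings, so $\sum_i(\ell_i)_+\le2M+M'$. Since $2\ell_i\ge2+v_i-v_{i+1}$, we obtain \eqref{top}. Every level is at most $S(\ul v)$. If all levels are at most $X$, then $v_i^l-X\le v^{l-1}_i\le v^l_{i+1}+X$, which gives the count.
\end{proof}

Write $\mu'\prec\mu$ if $\mu_i\le\mu'_i\le\mu_{i+1}$ for all $i$. For deep $v$, we call a pattern \emph{admissible} if
\[
\mu(v^{l-1},s)\prec\mu(v^l,s)\qquad\text{for all }2\le l\le n\text{ and all }s\ge0.
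\]
All rows of an admissible pattern are deep.

\begin{lemma}\label{admissible}
If $v$ is deep, then $\Psi_n(x)=\sum_{\ul v\text{ admissible}}\Psi(\ul v,x)$.
\end{lemma}

\begin{proof}
The series converges uniformly by Lemma \ref{single}. So it suffices to test both sides against a locally constant function $\phi$ supported on $v_p(x)=v$. Put $\Phi(g)=\phi(x(g))e(W(g)/p)$ on the big cell, and $\Phi=0$ elsewhere. We begin with two observations that do not require $v$ to be deep.

First, the two-sided average $\Phi^\natural$ of $\Phi$ over $T(\Z_p)$ is integrable for $d^*b$. Indeed, averaging over a small open subgroup shows that $\Phi^\natural(uau')=0$ unless all superdiagonal entries of $u,u'$ are bounded in terms of $\phi$. By \eqref{edges}, each edge occurs in one of these entries, together with edges disjoint from it. On the part of $B$ belonging to a pattern with largest level $\ell$, this condition therefore defines a set of measure $O_{\phi,p}(p^{-\ell})$. This is summable over the patterns.

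We can thus define $[\chi,\phi]=\int_B\chi\Phi^\natural\,d^*b$ for every bounded $T(\Z_p)$-bi-invariant function $\chi$ supported on matrices whose diagonal entries are units. It equals $\int\chi\Phi\,d^*b$ whenever the latter integral converges absolutely.

Secondly, we claim:
\begin{itemize}
\item[($*$)] If $\chi$ is bi-invariant under $B\cap K_s$ and vanishes wherever $\inv_s=\mu(v,s)$, then $[\chi,\phi]=0$.
\end{itemize}
By dominated convergence we may assume that $\chi$ is supported on a single level set of $\inv_s$. Regard $\chi\,db$ as a measure on $G$, and average it on both sides against $\theta$ over $U\cap K_s$. This does not change its pairing with $\Phi$. Since $J_s=(U\cap K_s)(B\cap J_s)$, the result is a function $F$ as in Lemma \ref{support}, supported on the same level set. That lemma gives $F\Phi=0$. As $db$ and $d^*b$ are proportional on the support of $\Phi$, the claim follows.

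Now fix rationals $0=s_0<\dots<s_J$. Let $\chi'_j$ be the indicator function of the lower triangular $b'\in\GL(n-1)$ with $\inv_{s_i}(b')\prec\mu(v,s_i)$ for all $i\le j$. Put $\chi_j(b)=\chi'_j(b^{n-1})1_{\Z_p^\times}(b_{nn})$. These functions have the bi-invariance required in ($*$) for every $s\ge s_j$. The function $\chi_0'$ is the indicator of the lower triangular matrices in $\GL(n-1,\Z_p)$.

The matrix $b^{n-1}$ is a submatrix of $b$, and its inverse is a submatrix of $b^{-1}$. Hence $\inv_s(b^{n-1})\prec\inv_s(b)$. We may therefore apply ($*$) to $\chi_0-1_{B(\Z_p)}$ with $s=0$, and to $\chi_{j-1}-\chi_j$ with $s=s_j$. Together with \eqref{asB}, this gives
\[
\int\Psi_n\phi\,d^*x=[\chi_J,\phi]=\sum_{v'\in\Z^{n-1}}[\chi'_J,\phi_{v'}],
\]
where $\phi_{v'}(x^{n-1})$ is the restriction of $\int\phi(x^n)e(W_n/p)\,d^*x^n$ to $v_p(x^{n-1})=v'$.

Next apply ($*$) on $\GL(n-1)$, for $s=s_J,\dots,s_0$ in this order. We find that $[\chi'_J,\phi_{v'}]$ equals $\int\Psi_{n-1}\phi_{v'}\,d^*x^{n-1}$ if $\mu(v',s_j)\prec\mu(v,s_j)$ for all $j$, and vanishes otherwise. The case $J=0$ shows that these integrals are absolutely summable over $v'$. We let the $s_j$ exhaust the non-negative rationals and conclude by induction on $n$.
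\end{proof}

By the last two lemmas, Proposition \ref{deep} follows once we show that $S=S(\ul v)$ satisfies $S\ge\gamma(n)$ and \eqref{Sineq} for every admissible pattern. For $n=2$ we have $S=\ell_1\ge1+\ip v\rho$, which suffices. From now on $m=n-1\ge2$, and $\ul v$ is admissible.

\subsection{A soft argument}\label{soft}
For a function $f$ let $\Sigma_l(f(d))$ be the integral over $s\ge0$ of the sum of $f(d)$ over the blocks of $v^l$ at time $s$ that have length $d\ge2$. Integrating the derivative of \eqref{hull} gives
\begin{equation}\label{layers}
\ip{v^l}\rho=\Sigma_l\Big(\frac{d^3-d}6\Big).
\end{equation}

Let $(a,b]$ be an interval of length $d\ge2$ in row $l$, and let $a\le i<b$. The edges
\begin{equation}\label{matching}
x^{l-1}_j/x^l_j\quad(a<j\le i),\qquad x^l_{j+1}/x^{l-1}_j\quad(i<j<b)
\end{equation}
form a matching. The average over $i$ of its sum of levels is
\[
d-1+\frac2d\big(H^l(a,b)-H^{l-1}(a,b-1)\big),\qquad H^l(a,b)=\sum_{a<j\le b}\frac{a+b+1-2j}2\,v_j^l.
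\]
If $d\le Z$, then one of these matchings, or the empty one, has sum at least $\frac2Z(H^l(a,b)-H^{l-1}(a,b-1))$.

Take disjoint intervals $(a,b]$ of length at most $Z$ in row $m$. Apply this to $(a,b]$ in row $m$, to $(a,b-1]$ in row $m-1$, and so on. Matchings arising from different intervals are disjoint, and the sum telescopes. Thus $M\ge\frac2Z\sum H^m(a,b)$.

We use this for the intervals that are maximal among all blocks of $v^m$, at any time, of length at most $Z$. They are disjoint, because blocks only split. If $(a,b]$ is a block at time $s_0$, then \eqref{hull} gives $H^m(a,b)\ge\sum_{a<k<b}(V_k^m-V^m_k(s_0))$. The right hand side is the contribution to \eqref{layers} of the blocks inside $(a,b]$ at times $s\geq s_0$. Letting $s_0$ decrease to its infimum, we conclude that
\begin{equation}\label{dyadic}
\Sigma_m\big(d^2\,1_{Z/2<d\le Z}\big)\ll M\qquad(Z\ge2).
\end{equation}

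\subsection{A refined argument}\label{refined}
Fix $1\le j\le m$. For $l\le m$ let
\[
I_l(s)=\{i:\mu_i(v^l,s)=\mu_j(v^m,s)\},\qquad d_l(s)=\#I_l(s).
\]
This set is either empty or a block of $v^l$. By interlacing, $|d_l(s)-d_{l-1}(s)|\le1$, and $I_{l-1}(s)$ contains all elements of $I_l(s)$ except possibly the last.

Call $l$ \emph{active} at time $s$ if $d_m(s)^2>m$ and $d_{l'}(s)\ge2$ for $l\le l'\le m$. Every $2\le l\le m$ is active at time $0$. If $l$ is active at $s$ and $s'<s$, then $l$ is active at $s'$ and $I_l(s')\supseteq I_l(s)$. This follows by descending induction on $l$, since two blocks of the same row that meet are nested.

For $0\le i<l$ put
\[
\Gamma_i(s)=V^l_i(s)+V^l_{i+1}(s)-2V^{l-1}_i(s).
\]
Then $\Gamma_i(0)=0$. We claim that
\begin{equation}\label{Ml}
M_l\ge l-1+\Gamma_i(s).
\end{equation}
The matching \eqref{matching} for the full row has sum $l-1+V_i^l+V_{i+1}^l-2V_i^{l-1}$. This proves \eqref{Ml} when $i$ is a vertex of the polygon of $v^{l-1}$ at time $s$. Between two such vertices $\Gamma_i(s)$ is convex in $i$, because the polygon of $v^l$ is convex, that of $v^{l-1}$ is linear, and the quadratic terms add up to $s(l-1)$. So \eqref{Ml} holds for all $i$.

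Let $l$ be active at $s_1$, and choose $i$ with $i,i+1\in I_l(s_1)$. For $s\le s_1$ write $I_l(s)=(a,b]$, $I_{l-1}(s)=(a',b']$ and $d=b-a$. The two blocks have the same slope. For almost all $s$ the derivatives of the slopes agree too, and \eqref{hull} gives $a'+b'=a+b-1$. This leaves two cases, in which \eqref{hull} yields
\[
\Gamma_i'(s)=\begin{cases}d-1=\binom d2-\binom{d-1}2,&(a',b']=(a,b-1],\\[2pt] -d-1=\binom d2-\binom{d+1}2-1,&(a',b']=(a-1,b].\end{cases}
\]

We insert this into \eqref{Ml}, let $s_1$ tend to the supremum of the times at which $l$ is active, and sum over $l$. For fixed $s$, the lengths $d_l(s)$ walk from $d_m(s)$ down to $1$ in at most $m-1$ steps $\pm1$. So the second case occurs at most $(m-d_m(s))/2$ times. The binomial coefficients telescope, and we obtain
\[
M\ge\binom m2+\frac12\int_0^\infty(d_m(s)^2-m)_+\,ds.
\]
In particular $S\ge\gamma(n)$. Averaging over $j$ and using \eqref{layers}, we find
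\[
M\ge\gamma(n)+\frac1{2m}\Sigma_m\big(d(d^2-m)_+\big)\ge\gamma(n)+\frac3m\ip{v^m}\rho-\frac12\Sigma_m\Big(\min\Big(d,\frac{d^3}m\Big)\Big).
\]
By \eqref{dyadic} the last term is $\ll M\sum_Z\min(1/Z,Z/m)\ll Mn^{-1/2}$, where $Z$ runs over powers of $2$.

It remains to pass from row $m$ to row $n$. A block of $v$ of length $d\ge2$ gives rise to a block of $v^m$ with the same slope and of length at least $d-1$. Hence $\ip v\rho\le\ip{v^m}\rho+\Sigma_n(\binom d2)$. The set $\{i,i+1\}$ can be a block of $v$ only when $2s\le v_i-v_{i+1}$. So \eqref{top} and \eqref{dyadic} give
\[
\Sigma_n\Big(\binom d2\Big)\le\Sigma_m(d^2)+3S\ll S\log n.
\]
After multiplication by $3/n$ this is $O(Sn^{-1/2})$. This proves \eqref{Sineq}, and with it Proposition \ref{deep}.

\section{The degree of Hall--Littlewood polynomials}\label{sec5}

Let $y\in\Z^n$ be weakly increasing, and let $d_1,d_2,\dots$ be the multiplicities of its entries. Put
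\[
\sigma(y)=2k(y)+\sum_j\gamma(d_j),\qquad h(y)=\ip{y+2\rho}\rho=\sum_{i<n}\frac{i(n-i)}2(2+y_i-y_{i+1}).
\]

\begin{prop}\label{shallow}
There is an absolute constant $C_2$ such that $\sigma(y)\ge3h(y)/(n+C_2)$.
\end{prop}

\subsection{A sorting game}
A position of the game is a vector $\mu\in\Z^n$. We select two adjacent entries $(b,a)$ with $b>a$, and an opponent replaces them by $(a,b)$. If $b-a\ge2$, the opponent may instead choose $(b-1,a+1)$ or $(a+1,b-1)$. We call these two moves \emph{squeezes}. The game ends when the vector is weakly increasing.

Each move decreases $\|\mu\|$, or preserves it and decreases the number of inversions. So the game is finite. Let $\Lambda(\mu)$ be the least number such that we can always finish with at most $\Lambda(\mu)$ squeezes.

\begin{lemma}\label{cohom}
If $\mu$ is the decreasing rearrangement of $y$, then $2\deg_tP_y\le N(y)+\Lambda(\mu)$.
\end{lemma}

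\begin{proof}
In this proof all groups are complex. Let $\mc L_\nu$ be the line bundle on $G/B$ of weight $\nu$, normalized to be nef for decreasing $\nu$. The bundle $\mc L_\mu$ descends to an ample bundle on a partial flag variety $G/P$ of dimension $N(y)$. By the fixed point formula, the coefficient of $(-t)^j$ in $P_y$ is the equivariant Euler characteristic of $\Omega^j\otimes\mc L_\mu$ on $G/P$.

For $j=\deg_tP_y$ we therefore have $H^q(G/P,\Omega^j\otimes\mc L_\mu)\ne0$ for some $q$. The Akizuki--Nakano theorem gives $j+q\le N(y)$. Pull-back to $G/B$ is injective by the Leray--Hirsch theorem. So it suffices to show $\kappa(\nu)\le\Lambda(\nu)$ for all $\nu\in\Z^n$, where
\[
\kappa(\nu)=\max\{j-q:H^q(G/B,\Omega^j\otimes\mc L_\nu)\ne0\},\qquad\max\emptyset=-\infty.
\]

Broer \cite{Bro} proved that $H^q(G/B,\Omega^j\otimes\mc L)=0$ for nef $\mc L$ and $q>j$; see also \cite[Introduction]{Bri}. By Serre duality, $\kappa(\nu)\le0$ for increasing $\nu$. We reduce to this case by exact sequences of the kind used in \cite{Bro}.

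Let $\mf b$ be the homogeneous bundle attached to the Lie algebra of $B$. It is an extension of the trivial bundle of rank $n$ by $\Omega^1$. We claim that
\[
\kappa(\nu)=\max\{j-q-n:H^q(G/B,\textstyle\bigwedge^j\mf b\otimes\mc L_\nu)\ne0\}.
\]
The induced filtration of $\bigwedge^j\mf b$ gives the inequality $\ge$. Conversely, take $(j,q)$ realizing $\kappa(\nu)$ with $j$ maximal. The kernel of $\bigwedge^{j+n}\mf b\to\Omega^j$ is filtered by sums of bundles $\Omega^{j'}$ with $j'>j$, and for these $H^{q+1}(\Omega^{j'}\otimes\mc L_\nu)=0$. This proves the claim.

Let $\alpha$ be a simple root, with reflection $s_\alpha$ and minimal parabolic subalgebra $\mf p\supset\mf b$. Define $\kappa_\alpha$ by the last display, with $\mf p$ in place of $\mf b$. The exact sequence
\[
0\to\textstyle\bigwedge^j\mf b\otimes\mc L_{\nu-\alpha}\to\bigwedge^j\mf p\otimes\mc L_{\nu-\alpha}\to\bigwedge^{j-1}\mf b\otimes\mc L_\nu\to0
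\]
shows that, for all $\nu$,
\[
\kappa(\nu)\le\max\big(\kappa(\nu-\alpha),\kappa_\alpha(\nu-\alpha)-1\big),\qquad\kappa_\alpha(\nu)\le\max\big(\kappa(\nu),\kappa(\nu+\alpha)+1\big).
\]
By Demazure's lemma \cite{De}, $\kappa_\alpha(\nu-\alpha)$ equals $-\infty$ if $\ip\nu\alpha=1$, and equals $\kappa_\alpha(s_\alpha\nu)+1$ if $\ip\nu\alpha\ge2$. In the first case $\kappa(\nu)\le\kappa(s_\alpha\nu)$. In the second case
\[
\kappa(\nu)\le\max\big(\kappa(\nu-\alpha),\ \kappa(s_\alpha\nu),\ \kappa(s_\alpha\nu+\alpha)+1\big).
\]
The arguments on the right are the moves of the opponent, and $\kappa\le\Lambda$ follows by induction.
\end{proof}

\begin{lemma}\label{game}
If $y$ is the increasing rearrangement of $\mu$, then $\Lambda(\mu)\le-\frac6{2n+1}\ip y\rho$.
\end{lemma}

\begin{proof}
During the game, $y$ denotes the increasing rearrangement of the current position. Let $\bar y_j$ be the mean of $y_1,\dots,y_j$. We first show that
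\begin{equation}\label{oneside}
\Lambda(\mu)\le\Theta(y):=\sum_j(y_j-\bar y_j)=\sum_j\Big(1-\sum_{i=j}^n\frac1i\Big)y_j.
\end{equation}
We always select a pair $(b,a)$ with $a=y_1$. If there is none, then all minimal entries stand at the front, and we discard them.

Consider the part of $\sum_j(y_j-\bar y_j)$ with $y_j\ge y_1+2$. A squeeze raises the last entry $a$ of $y$ and lowers the first entry $b$. The term belonging to $b$ drops by $1$, no mean decreases, and no new term appears. Discarding minimal entries does not increase this sum either. All terms are non-negative, so \eqref{oneside} follows.

The game is invariant under reversing the order and changing all signs. Hence every bound for $\Lambda$ has a mirror image.

Now fix $1\le l\le n$, and translate so that $y_{\lceil l/2\rceil}=0$. Put $\omega=\sum_{l<i\le n}1/i$, $\beta_j=\sum_{l<i<j}1/i$ and
\[
\Xi(y)=\sum_j(-1-y_j)_++\sum_j(1+\beta_j)(y_j)_+.
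\]
As long as possible we select pairs with $b\ge0>a$. A squeeze then has $b\ge1$ or $a\le-2$, so it lowers $\Xi$ by at least $1$. Eventually the negative entries precede the others, and we sort the two parts separately.

By the mirror image of \eqref{oneside}, the negative part costs at most $\sum_j(-1-y_j)_+$ squeezes. Padding the other part with zeros does not decrease $\Theta$, so this part costs at most $\sum_j(1+\beta_j-\omega)(y_j)_+$. Together this is at most $\Xi(y)-\omega\sum_jy_j$. Since $\sum_jy_j$ never changes, we obtain for the initial position
\[
\Lambda(\mu)\le\Xi(y)-\omega\sum_jy_j\le\sum_{\lceil l/2\rceil<j\le l}y_j-\sum_{j\le\lfloor l/2\rfloor}y_j+\sum_{j>l}(y_j-\bar y_j).
\]
The right hand side is translation invariant. In terms of $T_i=\sum_{j\le i}(\bar y_n-y_j)$, the bound reads
\[
\Lambda(\mu)\le T_{\lfloor l/2\rfloor}+T_{\lceil l/2\rceil}+\sum_{j>l}\frac{T_j}j.
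\]
By \eqref{oneside} it holds for $l=0$ as well.

Add these inequalities for $0\le l\le n$ and their mirror images for $0\le l<n$. Each $T_i$ with $0<i<n$ receives weight $4$ from the first two terms and weight $2$ from the sums. Thus $(2n+1)\Lambda(\mu)\le6\sum_iT_i=-6\ip y\rho$.
\end{proof}

We have $N(y)+\sum_j\binom{d_j}2=N$ and $-\ip y\rho=\frac{n^3-n}6-h(y)$. Also $\gamma(d)\ge\binom d2-d$. So the two lemmas give
\begin{equation}\label{large}
\sigma(y)\ge\frac{6h(y)}{2n+1}-2n.
\end{equation}

\subsection{Small values of $h(y)$}
The term $2n$ in \eqref{large} is too large when $h(y)$ is small, and we need a second argument. By \cite[III.1--2]{Ma2},
\[
\mc R_y(\tau):=\sum_{w\in\mf S_n}w\Big(z^y\prod_{i<j}\frac{z_i-\tau z_j}{z_i-z_j}\Big)=\Pi_y(\tau)\,\tau^{N(y)}P_y(z;1/\tau).
\]
So $k(y)$ is the order of vanishing of $\mc R_y$ at $\tau=0$.

Partition the indices into intervals $I$, and let $y_I$ be the restrictions of $y$. Symmetrizing first within the intervals shows that $k(y)\ge\sum_Ik(y_I)$. If the partition does not separate equal entries of $y$, it follows that
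\begin{equation}\label{super}
\sigma(y)\ge\sum_I\sigma(y_I).
\end{equation}

Let $\lambda$ be the vector $y+2\rho$, translated to have sum zero.

\begin{lemma}\label{small}
We have $(n+2\|\lambda\|_\infty)k(y)\ge2h(y)-\|\lambda\|^2$. Moreover, $\sigma(y)\ge1$ if $h(y)>0$.
\end{lemma}

\begin{proof}
Dividing $\mc R_y$ by the symmetric unit $\prod_{i\ne j}(1-\tau z_i/z_j)$ gives
\[
\sum_{w\in\mf S_n}w\Big(z^y\prod_{i<j}\frac{z_i}{z_i-z_j}\cdot\frac1{1-\tau z_i/z_j}\Big).
\]
The coefficient of $\tau^{k(y)}$ is non-zero. Hence we can add $k(y)$ roots $e_i-e_j$ with $i<j$ to $\zeta=\lambda-\rho$ and obtain a vector $\zeta'$ with distinct entries.

If $h(y)>0$, then $y_{i+1}-y_i\le1$ for some $i$. So $y$ or $\zeta$ has a repeated entry, and in both cases $\sigma(y)\ge1$.

Let $\varphi(x)=(n^2/4-x^2)_+$. The entries of $\zeta'$ are distinct and congruent modulo $1$, so $\sum_i\varphi(\zeta'_i)\le n^3/4-\|\rho\|^2$. On the other hand,
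\[
\sum_i\varphi(\zeta_i)\ge n^3/4-\|\lambda-\rho\|^2=n^3/4-\|\rho\|^2+2h(y)-\|\lambda\|^2.
\]
Let $\hat x$ be the point of $[-n/2,n/2]$ nearest to $x$. By concavity of $\varphi$ on this interval,
\[
\varphi(x)-\varphi(x\pm X)\le(n/2\pm\hat x)X\qquad(X\ge0).
\]
So $\sum_i(\varphi(\zeta_i)-\varphi(\zeta'_i))$ is at most the sum of $n+\hat\zeta_i-\hat\zeta_j$ over the $k(y)$ roots. For $i<j$ we have $\hat\zeta_i-\hat\zeta_j\le2\|\lambda\|_\infty$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shallow}]
Write $h=h(y)$. We may assume $h>0$. For each fixed $\epsilon>0$, the assertion holds in the range $h\ge\epsilon n^3$ with a constant depending on $\epsilon$. This follows from \eqref{large} if $n$ is large, and from $\sigma(y)\ge1$ and $h\le n^3/6$ if $n$ is bounded.

We apply the notions of Section \ref{sec2} to $\lambda$. Its partial sums $V_i$ satisfy $\sum_iV_i=h$. Put $q(V)_i=2V_i-V_{i-1}-V_{i+1}$, so that
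\[
q(V)_i=2+y_i-y_{i+1}\le2,\qquad q(V(s))_i\le2s.
\]
At a vertex $i$ we have $q(V)_i\le q(V(s))_i$. So for $s<1$ the blocks do not separate equal entries of $y$, and \eqref{super} applies to them. For an interval $I$, the number $h(y_I)$ is the sum of the heights of $V$ above its chord over $I$.

The blocks at time $0$ satisfy $\sum_Ih(y_I)\ge h$. Treating them separately, we may assume that all $V_i\ge0$. We may also assume $h<\epsilon n^3$, where $\epsilon$ is a small absolute constant. We will show that $\sigma(y)\ge3h/n$.

Let $I$ run over the blocks at time $1/20$. By \eqref{hull}, a block of length $d\ge2$ satisfies $d^3/160\le h(y_I)\le h$. Thus $d\ll\epsilon^{1/3}n$, and the first paragraph gives $\sigma(y_I)\gg h(y_I)/d$. If $\sum_Ih(y_I)\ge h/20$, then \eqref{super} yields $\sigma(y)\gg\epsilon^{-1/3}h/n$, which suffices.

Otherwise put $V^*=V(1/20)$, so that $0\le V^*\le V$ and $\sum_i(V_i-V_i^*)\le\sum_Ih(y_I)<h/20$. Summation by parts gives
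\[
\|\lambda\|^2=\ip{q(V)}V=\ip{q(V^*)}V+\ip{q(V)}{V-V^*}\le\frac h{10}+\frac h{10}.
\]
Since $V\ge0$, every positive entry of $\lambda$ is followed at some point by a negative one, and every negative entry is preceded by a positive one. Also $\lambda_{i+1}\ge\lambda_i-2$. Hence $\|\lambda\|_\infty^3\ll\|\lambda\|^2<\epsilon n^3$, and so $\|\lambda\|_\infty\le n/10$. Lemma \ref{small} now gives $\frac65nk(y)\ge\frac95h$, that is, $2k(y)\ge3h/n$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

If $\mc Q>p^{|r|}$, the trivial bound suffices. So let $\mc Q\le p^{|r|}$, and use the notation of Proposition \ref{factor}. Then $\|v\|\ll1+|r|$, and we may assume $y\in\Z^n$. Put $h_j=\ip{v(a_j)}\rho\ge0$. By \eqref{height},
\[
h(y)+\sum_jh_j=|r|-\log_p\mc Q\geq 0.
\]

Let $S_j$ be the exponent that Proposition \ref{deep} provides for $\Psi_{d_j}(x(a_j))$. Adding \eqref{Sineq} with weight $d_j/n$ to the inequality $S_j\ge\gamma(d_j)$ with weight $1-d_j/n$, we find
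\[
(1+C_1n^{-1/2})S_j\ge\gamma(d_j)+\frac{3h_j}n.
\]
Proposition \ref{shallow} therefore gives
\[
(1+C_1n^{-1/2})\Big(2k(y)+\sum_jS_j\Big)\ge\sigma(y)+\frac3n\sum_jh_j\ge\frac{3(|r|-\log_p\mc Q)}{n+C_2}.
\]
On the other hand, by Propositions \ref{factor} and \ref{deep},
\[
\Kl_p(\psi,\psi',C^*w_l)\ll(1+|r|)^{2N}p^{|r|-k(y)-\frac12\sum_jS_j}.
\]
The theorem follows with $C_0=C_1+C_2+C_1C_2$.

\section{Proof of Theorem \ref{thm2}}

Put $s=2m-1$. Choose $A'$ with $A'_j/A'_{j+1}=p^{1+\nu_j}$ and $A'_n=1$, let $A\in A'T(\Z_p)$, and set
\[
r_{n-k}=sk(n-k)+\sum_{i\le k}v_p(A'_i/A'_{n+1-i})\ge0.
\]
Then $v=2s\rho$ and $y=0$, and \eqref{height} gives $p^{|r|}=\mc Q\,p^{m(n^3-n)/3}$. By Proposition \ref{factor}, the Kloosterman sum equals $p^{|r|}\Psi_n(x)$. As $A$ varies, $x$ runs through all vectors of valuation $v$. We have to find characters for which the sum has absolute value at least $p^{|r|-mN}$.

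Since $\mu(v,s)=0$, statement ($*$) allows us to restrict the integral \eqref{asB} to $B\cap K_s$. We conjugate by $D$, with $\varpi=p^s$. This turns $B\cap K_s$ into $B(\Z_p)$, the phase into $W/p^{2m}$, and the corner minors into a vector $t\in(\Z_p^\times)^n$, which we may choose freely.

Let $X_t=\{b\in B:\Delta_k(b)=t_k\text{ for all }k\}$. The map $(\Delta_k)_k$ is smooth on the big cell and left $U$-invariant, and $UB$ is open in $G$. So $X_t$ is smooth over $\Z_p$ of relative dimension $N$. Taylor expansion, as in \cite{DF}, gives
\begin{equation}\label{stat}
\Psi_n(x)=p^{-2mN}\sum_{b\in X_t(\Z/p^{2m}\Z)}e\Big(\frac{W(b)}{p^{2m}}\Big)=p^{-mN}\sum_{b\text{ critical}}e\Big(\frac{W(b)}{p^{2m}}\Big).
\end{equation}
The last sum runs over the critical points of $W$ on $X_t(\Z/p^m\Z)$, each lifted arbitrarily to $X_t(\Z/p^{2m}\Z)$.

A point $b$ is critical if and only if some covector $dW-\sum_kc_k\,d\Delta_k$ on $G$ annihilates the tangent space of $B$ at $b$. The covectors of this form are the maps $Z\mapsto\tr(Xb^{-1}Z)$ for which both $X-f$ and $bXb^{-1}-f$ are upper triangular, with $f$ as in the proof of Lemma \ref{support}. Such a map annihilates the tangent space of $B$ exactly when $X$ is strictly lower triangular, and then $X=bXb^{-1}=f$. So the critical points are the Toeplitz matrices $b=\sum_{0\le i<n}z_if^i$ in $X_t$.

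As a polynomial in $z$, the minor $\Delta_k$ is homogeneous of degree $k$. If $z_i$ is the last non-zero coordinate, then $\Delta_{n-i}=z_i^{n-i}$. Hence these polynomials have no common zero except $0$, and $z\mapsto(\Delta_k)_k$ is a finite map of degree $n!$. In characteristic zero it is \'etale over a dense open set.

For large $p$ we can therefore choose $t$ such that the fibre over $t$ modulo $p$ is \'etale and has a rational point. By Hensel's lemma, the last sum in \eqref{stat} then has between $1$ and $n!$ terms.

Each term is congruent to $1$ modulo the prime above $p$. So for $p>n!$ the sum is a non-zero algebraic integer, and one of its Galois conjugates has absolute value at least $1$. Galois conjugation of the Kloosterman sum multiplies all $\psi_j$ and $\psi'_j$ by a unit. This completes the proof.

\end{document}
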